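# Riemann–Roch without projective hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Adams–Riemann–Roch and Grothendieck–Riemann–Roch theorems for every proper local complete intersection morphism of quasi-compact quasi-separated schemes. The formulas hold in algebraic $K$-theory itself, including the higher and relative groups. We assume no projectivity, global factorization, resolution property, regularity or base field. This solves, for schemes, the problem posed by Grothendieck in SGA 6, Exposé XIV, §2.

## 1. Introduction

All schemes and derived schemes are quasi-compact and quasi-separated, and $K(X)$ is the $K$-theory space of perfect complexes [TT]. A morphism $f:X\to Y$ of derived schemes is *quasi-smooth* if it is of finite presentation and its cotangent complex $L_f$ has homological Tor-amplitude $[0,1]$. For ordinary schemes this means that $f$ is a local complete intersection (lci) morphism [KR]. If $f$ is also proper, $f_*$ preserves perfect complexes [To].

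Let $\psi^k$ be the Adams operation. Let $\theta^k$ be Bott's multiplicative class, with $\theta^k(\ell)=1+\ell+\dots+\ell^{k-1}$ for a line bundle $\ell$. Both are recalled in §2. For a morphism $Y'\to Y$, put $K_n(Y,Y')=\pi_n\operatorname{fib}(K(Y)\to K(Y'))$.

**Theorem A.** *Let $Y$ be a scheme. Let $f:X\to Y$ be a proper lci morphism, or more generally a proper quasi-smooth morphism from a derived scheme. For every $k\ge1$ there is a homotopy*
$$\psi^k(f_*x)\simeq f_*\big(\theta^k(-L_f)\,\psi^k(x)\big)$$
*of maps $K(X)\to K(Y)[1/k]$, natural under arbitrary base change.*

*In particular, let $Y'\to Y$ be any morphism of schemes, and let $X'$ be the derived base change of $X$. Then the formula holds in $K_n(Y,Y')[1/k]$ for all $n\ge0$ and all $x\in K_n(X,X')$.*

Taking $Y'$ empty gives the absolute groups. Taking $Y'$ open gives $K$-theory with supports.

Let $F^\bullet$ be the $\gamma$-filtration on $K_0(-)_{\mathbb Q}$, and let $\operatorname{Gr}$ be its associated graded ring. Write $K_n^{(i)}$ for the part of a rational $K$-group on which every $\psi^k$ acts by $k^i$.

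**Theorem B.** *Let $f$ be as in Theorem A, of virtual relative dimension $d$, and put $T_f=L_f^\vee$.*

1. *We have $f_*F^iK_0(X)_{\mathbb Q}\subset F^{i-d}K_0(Y)_{\mathbb Q}$. Thus $f_*$ induces a map $f_!:\operatorname{Gr}^iX\to\operatorname{Gr}^{i-d}Y$.*
2. *For $x\in K_0(X)$ we have $\operatorname{ch}(f_*x)=f_!\big(\operatorname{ch}(x)\operatorname{td}(T_f)\big)$.*
3. *Identify $\operatorname{Gr}X$ with $K_0(X)_{\mathbb Q}$ by $\operatorname{ch}$. For all $n\ge0$ and all $Y'\to Y$, the map $y\mapsto f_*(\operatorname{td}(T_f)^{-1}y)$ sends $K_n(X,X')^{(i)}$ to $K_n(Y,Y')^{(i-d)}$.*

### Previous results

*Projective morphisms.* Parts (1) and (2) of Theorem B are the main theorem of [SGA6] when $f$ is projective and $Y$ has an ample line bundle. Khan [Kh1, Theorem 6.22] extended this theorem to projective quasi-smooth morphisms over arbitrary bases. For the Adams form and for higher $K$-theory, see Fulton–Lang [FL], Gillet [Gi], Soulé [So] and Köck [Kö]. These proofs factor $f$ through a projective bundle. Grothendieck asked for the removal of the projective hypothesis in [SGA6, XIV.2]; see [NN, To] for the history.

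*Proper morphisms.* Fulton and Gillet [FG] proved Riemann–Roch with values in Chow groups for algebraic schemes over a field. Navarro and Navarro [NN] treated proper morphisms between smooth schemes over a finite-dimensional noetherian base, using homotopy $K$-theory. Khan [Kh2] treated quasi-smooth morphisms, even of stacks, using $G$-theory and motivic Borel–Moore homology. These results take values in $\mathbb A^1$-invariant theories, so they do not give the formula in $K(Y)$ when $Y$ is singular.

*Relative groups.* There are relative formulas for homotopy $K$-theory in [Na, NN]. Köck and Turner [KT] construct exterior powers on higher relative $K$-groups by generators and relations, with Riemann–Roch as their stated goal. We use the operations on the homotopy fibre, and do not compare them with that presentation.

To my knowledge, Theorems A and B are new already for smooth $f$ and $n=0$. For an example of the relative statement, take a non-projective first-order deformation of a K3 surface, with $Y=\operatorname{Spec}\mathbb C[\epsilon]$ and $Y'=\operatorname{Spec}\mathbb C$. There is no projective factorization, and the relative homotopy $K$-groups vanish, although $K_n(Y,Y')\ne0$ for $n\ge1$.

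### Method

Nori [No] derived Riemann–Roch from a fixed point formula for the cyclic permutation of $X^k$. Two difficulties arise in our setting. The integer $k$ need not be invertible on $Y$, and the diagonal of an lci morphism need not have finite Tor-dimension.

For the first, we replace the cyclic tensor power by a $\mathbb Z/k$-graded norm functor defined over $\mathbb Z$ (§4). For the second, we prove an extension theorem (§3): a natural homotopy of maps out of $K$-theory, given for morphisms between smooth affine $\mathbb Z$-schemes, extends uniquely to all separated quasi-smooth morphisms over affine bases of finite type. The norm turns Riemann–Roch into a statement that makes sense without properness (§5). We can therefore prove it for smooth affine schemes, where dévissage and homotopy invariance are available (§6).

The norm is a case of Ferrand's construction [Fe], and its Künneth formula is modelled on Deligne's [De]. The concentration argument follows Segal and Thomason [Th]. The extension theorem is inspired by the Bhatt–Lurie theorem and Mathew's criterion in [EHKSY, Appendix A].

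## 2. Operations on $K$-theory

We use $\infty$-categories, and naturality is always meant coherently. Rings may be animated. Tensor products, fibre products and functors on modules are derived, and *surjective* means surjective on $\pi_0$.

Write $\mathbb K$ for nonconnective $K$-theory. Then $K$, $K[1/k]$ and $K_{\mathbb Q}$ denote the infinite loop spaces of $\mathbb K$, $\mathbb K[1/k]$ and $\mathbb K_{\mathbb Q}$. They are Zariski sheaves and commute with filtered colimits of rings.

Let $\mathrm{Sm}$ be the category of smooth affine $\mathbb Z$-schemes. Let $\mathcal V$ be the presheaf of groupoids of vector bundles. On affines, $K$ is the group completion of $(\mathcal V,\oplus)$. The group completion of a commutative monoid is the cofibre of its diagonal, so
$$K\simeq\mathcal V^2/\mathcal V=\operatorname*{colim}_{[n]\in\Delta^{op}}\mathcal V^{n+2}.\tag{2.1}$$

A functor of stable categories is *polynomial* if it is $k$-excisive for some $k$. We use the following results of [BGMN, §§1–3].

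* **(P1)** A functor of degree $\le k$ from finite projective $B$-modules to a presentable stable category extends uniquely to a $k$-excisive functor on $D(B)$ that preserves filtered colimits. On connective modules this is the nonabelian derived functor.
* **(P2)** Suppose a polynomial functor sends an additive subcategory into a thick subcategory $\mathcal D$. Then it sends the thick subcategory generated by that additive subcategory into $\mathcal D$.
* **(P3)** The $K$-theory space is functorial in polynomial functors. On $K_0$, a functor $F$ induces the unique polynomial map with $[M]\mapsto[FM]$. A polynomial map on the group completion of a monoid is determined by its values on the monoid.

**Lemma 2.1.** *Let $\mathcal F$ be a finite product of copies of $K$, $K[1/k]$ or $K_{\mathbb Q}$. Consider natural transformations $K^m\to\mathcal F$ on derived schemes, on schemes, or on $\mathrm{Sm}$. In each case, their homotopy classes correspond bijectively to the natural maps $K_0^m\to\pi_0\mathcal F$ on $\mathrm{Sm}$.*

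*Proof.* On affines, $K$ is left Kan extended from $\mathrm{Sm}$ [EHKSY, Appendix A]. The indexing categories are sifted, so the same holds for $K^m$. With Zariski descent, this reduces us to $\mathrm{Sm}$.

There the statement is Riou's theorem [Ri, §1], whose proof allows these coefficients. By [MV], $K^m$ is motivically equivalent to an increasing union of schemes $S_n$, each a finite disjoint union of products of Grassmannians. The towers $\pi_*\mathcal F(S_n)$ have surjective transition maps. So the homotopy classes form the group $\lim\pi_0\mathcal F(S_n)$. Jouanolou's device identifies this with the group of natural maps on $\mathrm{Sm}$. ∎

The lemma defines $\lambda^k,\psi^k:K\to K$ and $\theta^k:K\to K[1/k]$ on all derived schemes, and gives their usual identities. It also identifies $\lambda^k$ with the operation induced by derived exterior powers.

We take $\psi^k$ pointed. Pointed maps to a group object are pointed homotopic as soon as they are homotopic. Hence $\psi^k$ acts unambiguously on higher and relative $K$-groups, additively and compatibly with multiplication by $K_0$.

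Let $\mathcal P$ be the presheaf of perfect complexes of Tor-amplitude $[0,1]$ and their equivalences.

**Lemma 2.2.** *Let $\mathcal F$ be as above. Two transformations $\mathcal P\times K\to\mathcal F$ on $\mathrm{Sm}$ are homotopic if they agree on $\pi_0$ at all pairs $(V\oplus V'[1],x)$, with $V,V'$ vector bundles.*

*Proof.* Let $\mathcal T$ be the presheaf of maps $V'\to V$ of vector bundles. The monoid $\mathcal V$ acts on it by adding identity maps. Taking the cofibre and forgetting the map give
$$\mathcal P\longleftarrow\mathcal T/\mathcal V\longrightarrow\mathcal V^2/\mathcal V=K.$$
By Lemma 2.1 it suffices to show that both arrows are $\mathbb A^1$-equivalences. For the right arrow, scale the map $V'\to V$ to zero.

For the left arrow, colimits of presheaves are universal, so we may pull back along a point $L\in\mathcal P(S)$. The pullback is $\mathcal T_L/\mathcal V$. Here $\mathcal T_L$ classifies surjections $\phi:V\to L$ from vector bundles, and $\mathcal V$ acts by adding bundles with the zero map to $L$. Fix one surjection $\phi_0:V_0\to L$ over $S$. The formula
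$$(V,\phi)\longmapsto\big(V_0\oplus V,\ (u\phi_0,(1-u)\phi)\big),\qquad u\in\mathbb A^1,$$
defines a $\mathcal V$-equivariant homotopy of $\mathcal T_L$. At $u=0$ it is the action of $V_0$, which induces the identity on the quotient. At $u=1$ it factors equivariantly through $S\times\mathcal V$, whose quotient is $S$. So $\mathcal T_L/\mathcal V\to S$ is an $\mathbb A^1$-homotopy equivalence. ∎

## 3. The extension theorem

Let $\mathcal Q$ be the following category. An object $X/Y$ is a separated quasi-smooth morphism $X\to Y$, where $Y$ is an ordinary affine scheme of finite type over $\mathbb Z$. A morphism $X'/Y'\to X/Y$ is a commutative square for which $X'\to X\times_YY'$ is an open immersion.

Let $\mathcal Q_0$ be the full subcategory on the objects with $X,Y\in\mathrm{Sm}$. Every morphism in $\mathrm{Sm}$ is such an object.

A presheaf on $\mathcal Q$ is a *sheaf* if, for each $X/Y$, its restriction to the open subschemes of $X$ is a Zariski sheaf. We regard $K$ as the sheaf $X/Y\mapsto K(X)$.

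**Theorem 3.1.** *For every sheaf of spaces $\mathcal F$ on $\mathcal Q$, restriction is an equivalence*
$$\operatorname{Map}_{\mathcal Q}(K,\mathcal F)\xrightarrow{\ \sim\ }\operatorname{Map}_{\mathcal Q_0}(K,\mathcal F).$$

A *germ* is a pair $(A,B)$ as follows. The ring $A$ is almost of finite type: $\pi_0A$ is a finitely generated ring, and each $\pi_nA$ is a finite $\pi_0A$-module. The $A$-algebra $B$ is a local ring of a quasi-smooth derived $A$-scheme.

A morphism $(A,B)\to(A',B')$ is a commutative square such that $B\to B'$ is local and $B\otimes_AA'\to B'$ is a localization at a prime. It is *surjective* if $A\to A'$ is surjective; in that case $B'=B\otimes_AA'$. A *model* is a germ $(\mathcal O(Y),\mathcal O_{X,x})$ with $X/Y\in\mathcal Q_0$.

**Lemma 3.2.**

1. *Every germ receives a morphism from a model.*
2. *Every morphism from a model factors as a morphism to a model followed by a surjection.*
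3. *Two surjections with a common target have a fibre product. It is computed on rings, and its projections are surjective.*

*Proof.* (1) Write $B$ as a local ring of a derived quotient $A[x_1,\dots,x_n]/(g_1,\dots,g_r)$ [KR, §2.3]. Let $G_1,\dots,G_r$ be generic polynomials in the $x_i$ of sufficiently large degree. Let $A_0$ be the polynomial ring over $\mathbb Z$ on their coefficients. Eliminating the constant coefficients shows that $A_0[x]/(G)$ is a polynomial ring over $\mathbb Z$. Specialize $G$ to $g$ and localize.

(2) Given $(A_0,B_0)\to(A,B)$, extend $A_0\to A$ to a surjection $A_0[y_1,\dots,y_s]\to A$. Then localize $B_0[y]$ at the preimage of the maximal ideal of $B$.

(3) Let $(A_i,B_i)\to(A_3,B_3)$ be surjective for $i=1,2$. Put $A=A_1\times_{A_3}A_2$ and $B=B_1\times_{B_3}B_2$. The ring $B$ is local; let $\kappa$ be its residue field. Choose a map $\mathbb Z[y_1,\dots,y_s]\to A$ that surjects onto $A_1$ and $A_2$. The Mayer–Vietoris sequence shows that each $\pi_nA$ is finite over $\mathbb Z[y]$. So $A$ is almost of finite type.

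Milnor patching [SAG, Theorem 16.2.0.2] states that
$$D(A)_{\ge0}\simeq D(A_1)_{\ge0}\times_{D(A_3)_{\ge0}}D(A_2)_{\ge0}.\tag{3.1}$$
In particular $B\otimes_AA_i=B_i$.

Choose a local ring $P$ of some $A[x_1,\dots,x_n]$ and a local $A$-algebra map $P\to B$ that surjects onto $B_1$ and $B_2$. As before, each $\pi_jB$ is finite over $\pi_0P$. The map $P\to B$ becomes surjective after applying $-\otimes_AA_1$, so it is surjective by Nakayama's lemma.

By base change to $A_1$, the complex $L_{B/P}\otimes_B\kappa$ is concentrated in degree $1$. Since $L_{B/P}$ is almost perfect, $L_{B/P}[-1]$ is finite free. Lift a basis to elements $g_1,\dots,g_r\in\pi_0\operatorname{fib}(P\to B)$. They generate this module, again by Nakayama's lemma. The map $P/(g)\to B$ is then an isomorphism on $\pi_0$ and has zero cotangent complex. It is therefore an equivalence [SAG, Corollary 25.3.6.6]. Thus $(A,B)$ is a germ.

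Finally, suppose a germ $(A_0,B_0)$ maps compatibly to the $(A_i,B_i)$. Let $B'$ be the localization of $B_0\otimes_{A_0}A$ at the preimage of the maximal ideal of $B$. The map $B'\to B$ becomes an equivalence after base change to $A_1$ and to $A_2$. By (3.1) it is an equivalence. This proves the universal property. ∎

Fix $m\ge0$. A *decorated* germ is a germ with an $m$-tuple of finite free $B$-modules. Morphisms include identifications of these modules after base change. Lemma 3.2 holds for decorated germs too. For part (3), note that bases lift along surjections of local rings.

**Lemma 3.3.** *The category of decorated models mapping to a given decorated germ is weakly contractible.*

*Proof.* Call this category $\mathcal M$. Let $\mathcal L\supset\mathcal M$ be the category of all decorated germs mapping to the given one. Limits below are taken in $\mathcal L$.

By Lemma 3.2(1), $\mathcal M$ is nonempty. By subdivision, it suffices to connect any functor $D:I\to\mathcal M$ from a finite poset to a constant functor by natural transformations.

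We construct $D\to D'$, with $D'$ valued in $\mathcal M$, such that each map
$$D'(i)\to M_i:=\lim_{j>i}D'(j)$$
is surjective. Suppose this has been done on an upward closed subset $J\subset I$. Then the limits of $D'$ over upward closed subsets of $J$ exist, and the restriction maps between them are surjective. This follows by induction from Lemma 3.2(3), because adding a minimal element $i$ to such a subset $J'$ replaces its limit by
$$\big(\lim_{J'}D'\big)\times_{M_i}D'(i).$$
Now let $i$ be maximal in $I\setminus J$. Define $D'(i)$ by applying Lemma 3.2(2) to $D(i)\to M_i$. This completes the induction.

The limit $\lim_ID'$ therefore exists. By Lemma 3.2(1) it receives a map from some $c\in\mathcal M$. We obtain $D\to D'\leftarrow c$. ∎

*Proof of Theorem 3.1.* Let $\iota:\mathcal Q_0\to\mathcal Q$ be the inclusion, and let $\iota_!$ be left Kan extension of presheaves. We show that $\iota_!\iota^*K\to K$ becomes an equivalence after sheafification. Sheafification is computed on the Zariski site of each $X$. These spaces are noetherian of finite dimension, so it suffices to check stalks [HTT, §7.2.4].

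Fix $X/Y\in\mathcal Q$ and $x\in X$, with germ $(A,B)$. For any presheaf $\mathcal E$ on $\mathcal Q_0$ we have
$$(\iota_!\mathcal E)_x\simeq\operatorname*{colim}_{\xi\to(A,B)}\mathcal E_\xi ,$$
where $\xi$ runs over models and $\mathcal E_\xi$ is the stalk at $\xi$. Indeed, both sides preserve colimits in $\mathcal E$. If $\mathcal E$ is represented by $X_0/Y_0$, then by spreading out both sides are
$$\coprod_{x_0\in X_0}\operatorname{Map}\big((\mathcal O(Y_0),\mathcal O_{X_0,x_0}),(A,B)\big).$$

We must therefore show that $\operatorname{colim}K(B_0)\to K(B)$ is an equivalence, where the colimit is over models $(A_0,B_0)\to(A,B)$. By (2.1) we may replace $K$ by $\mathcal V^m$. The fibre of
$$\operatorname{colim}\mathcal V(B_0)^m\to\mathcal V(B)^m$$
over a tuple of modules is the classifying space of the category in Lemma 3.3. It is contractible. ∎

## 4. An integral substitute for the cyclic power

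Fix $k\ge2$; Theorem A is trivial for $k=1$. From now on, *graded* means $\mathbb Z/k$-graded, and the degree is called the *weight*.

### The affine construction

Let $A$ be a polynomial ring over $\mathbb Z$, let $B$ be a polynomial $A$-algebra, and let $M$ be a free $B$-module. Put $\Gamma_A(M)=(M^{\otimes_Ak})^{S_k}$. Then $\Gamma_A(A[t])=A[e_1,\dots,e_k]$, where the $e_j$ are the elementary symmetric functions. Define
$$N_A(M)=\Gamma_A(M[t])/(e_1,\dots,e_{k-1},e_k-1).$$
Giving $t$ weight $1$ makes $N_A(B)$ a graded $\Gamma_A(B)$-algebra and $N_A(M)$ a graded $N_A(B)$-module.

As an $A[e]$-module, $\Gamma_A(M[t])$ is a direct sum of rings of invariants of Young subgroups in $A[t_1,\dots,t_k]$. It is therefore free. So the quotient above agrees with the derived quotient, and it is free over $A$.

For orientation: after inverting $k$ and adjoining roots of unity, $N_A(M)$ becomes $M^{\otimes k}$, graded by the eigenvalues of the cyclic permutation. We will not use this.

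Extend $\Gamma$ and $N$ by sifted colimits to all triples $(A,B,M)$ with $M$ connective. Then extend them by (P1) to all $M\in D(B)$. The resulting functors of $M$ are $k$-excisive and natural in $(A,B)$. They commute with base change in $A$ and with restriction of scalars in $B$, as one checks on the free triples. For flat modules over ordinary rings they are given by the original formulas.

Since $N_B(B)=B$, naturality gives a map of graded algebras
$$N_A(B)\to B,\tag{4.1}$$
with $B$ in weight zero.

For the rest of this section, $Y=\operatorname{Spec}A$ is an ordinary scheme of finite type over $\mathbb Z$. Powers of $Y$-schemes are taken over $Y$. A module is *coherent* if it is bounded and has finitely generated homotopy groups.

**Lemma 4.1.** *Let $B$ be quasi-smooth over $A$. Then $\Gamma_A(B)$ is bounded and almost of finite type. For $M\in\operatorname{Perf}(B)$, the module $N_A(M)$ is coherent over $\Gamma_A(B)$ and has finite Tor-amplitude over $A$.*

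*Proof.* Choose a surjection $P=A[x_1,\dots,x_n]\to B$. Then $B$ and $M$ are perfect $P$-modules. By Noether's theorem, $\Gamma_A(P)$ is of finite type and $P^{\otimes k}$ is finite over it. Likewise $\Gamma_A(P^r[t])$ is finite over $\Gamma_A(P)[e_1,\dots,e_k]$. Hence $\Gamma_A(P^r)$ and $N_A(P^r)$ are finite $\Gamma_A(P)$-modules, and they are flat over $A$. Now apply (P2). ∎

For $U=\operatorname{Spec}B$ as in the lemma, put $U^{(k)}=\operatorname{Spec}\Gamma_A(B)$. Its classical truncation is the usual scheme of divided powers. The map $U^k\to U^{(k)}$ is finite and surjective. The geometric points of $U^{(k)}$ are the effective zero-cycles of degree $k$ on the geometric fibres of $U/Y$ [De, §6.3; Ry].

Let $U'\to X$ be an étale map, with $U'$ affine and $X/Y\in\mathcal Q$. Call a cycle on $U'$ *regular over $X$* if its support maps injectively to $X$. This is an open condition, because the complement of the diagonal in $U'\times_XU'$ is closed in $U'\times_YU'$.

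**Lemma 4.2.** *Let $U'=\operatorname{Spec}B'\to U=\operatorname{Spec}B$ be étale. On the locus of cycles regular over $U$, the map $U'^{(k)}\to U^{(k)}$ is étale. On this locus, the pullback of $N_A(M)$ is $N_A(M\otimes_BB')$ for all $M\in D(B)$, and similarly for $\Gamma_A$.*

*Proof.* First let $U$ be an affine space over $Y$. On the regular locus, the étale $S_k$-equivariant map $U'^k\to U^k$ preserves stabilizers of geometric points. The strict henselization of a finite group quotient at a point is the ring of invariants of the stabilizer on the strict henselization upstairs. So on this locus the map of quotients is étale, and the quotient square is cartesian. Invariants commute with flat base change, which proves the assertions for finite free $M$. They follow for all $M$ by (P1).

In general, embed $U$ as a closed subscheme of an affine space $U_0$. Lift $U'$ to an affine étale $U_0$-scheme $U'_0$. Apply the first case to $B$ and $M$, viewed as $\mathcal O(U_0)$-modules. On the regular loci, it shows that $U'^{(k)}\to U^{(k)}$ is the base change of $U_0'^{(k)}\to U_0^{(k)}$, and it gives the assertion about $M$. ∎

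### The global construction

Let $f:X\to Y$ be an object of $\mathcal Q$. We use the charts of [Ry]. Let $j:U\to X$ be the disjoint union of a finite affine open cover. The terms $U_n$ of its Čech nerve are affine. Let $W_n\subset U_n^{(k)}$ be the locus of cycles regular over $X$.

By Lemma 4.2, the structure maps of $W_\bullet$ are étale. On geometric points, $W_\bullet$ is the Čech nerve of the surjection from the points of $W_0$ to the cycles of degree $k$ on $X$. An étale map that is bijective on geometric points is an isomorphism. Hence $W_\bullet$ is an étale equivalence relation. Its quotient is a noetherian derived algebraic space
$$g:W=X^{(k)}\longrightarrow Y.$$

A refinement of the cover induces an isomorphism of quotients, being étale and bijective on geometric points. The category of covers has binary products, so it is contractible. Thus $X^{(k)}$ is functorial on $\mathcal Q$. It commutes with base change in $Y$. For $X'\subset X$ open, $X'^{(k)}$ is the open subspace of cycles supported in $X'$.

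The preimages of the $W_n$ in $U_n^k$ form the Čech nerve of an étale cover of $X^k$. They are cartesian over $W_\bullet$, again by a check on geometric points. We obtain a finite surjection $X^k\to W$. It follows that $W$ is separated, and that $g$ is proper if $f$ is proper. Let
$$\delta:X\to W,\qquad x\mapsto k[x],$$
be the diagonal. It is finite, and we write $Z\subset W$ for its closed image.

For $E\in D(X)$, Lemma 4.2 shows that the modules $N_A(E(U_n))$, restricted to $W_n$, descend to a graded quasi-coherent sheaf $\mathbf N(E)$ on $W$. It is a module over $\mathcal A=\mathbf N(\mathcal O_X)$, and the functor $\mathbf N$ is $k$-excisive. The maps (4.1) give a map of graded algebras $\mathcal A\to\delta_*\mathcal O_X$. Both $\mathbf N$ and $\delta_*$ commute with pullback along morphisms of $\mathcal Q$.

**Proposition 4.3 (Künneth formula).** *There is an equivalence $N_A(f_*E)\simeq g_*\mathbf N(E)$, natural in $E\in D(X)$ and under base change.*

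*Proof.* Restriction to the $U_n$ defines a natural map
$$N_A(f_*E)\to\lim_{[n]\in\Delta}\mathbf N(E)(W_n)=g_*\mathbf N(E).$$
Its cofibre is $k$-excisive in $E$. By the finite Čech resolution, the additive subcategory $j_*D(U)$ generates $D(X)$ as a thick subcategory. By (P2), we may assume that $E=j_*M$.

Let $V_n\subset(U\times_XU_n)^{(k)}$ be the preimage of $W_n$. Its cycles are regular over the first factor $U$, so $V_n\to U^{(k)}$ is étale. A point of $V_n$ above a cycle $z$ is a lift to $U_n$ of the set $j(\operatorname{supp}z)$. Hence $V_\bullet$ is the Čech nerve of an étale cover of $U^{(k)}$.

We have $E(U_n)=M(U\times_XU_n)$. By Lemma 4.2, $\mathbf N(E)(W_n)$ is therefore the module of sections over $V_n$ of the pullback of $N_A(M)$. By étale descent, the limit is $N_A(M)=N_A(f_*E)$. ∎

## 5. Concentration on the diagonal

For $X/Y\in\mathcal Q$, let $\mathcal C(X/Y)$ be the thick subcategory of graded $\mathcal A$-modules generated by all weight shifts of
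$$P\otimes\mathbf N(E)\quad\text{and}\quad P\otimes\delta_*E,\qquad P\in\operatorname{Perf}(W),\ E\in\operatorname{Perf}(X).$$
Here the tensor products are over $\mathcal O_W$. By Lemma 4.1, its objects are coherent on $W$ and have finite Tor-amplitude over $Y$. These categories form a presheaf on $\mathcal Q$.

Let $q$ denote the weight shift, and put $\omega=\prod_{0<j<k}(1-q^j)$. Then
$$\Lambda:=\big(\mathbb Z[q]/(q^k-1)\big)[\omega^{-1}]=\mathbb Z[\zeta_k,1/k].$$
Define
$$H(X/Y)=\Omega^\infty\big(\mathbb K(\mathcal C(X/Y))[\omega^{-1}]\big),\qquad K_\Lambda(X)=\Omega^\infty\big(\mathbb K(\operatorname{Perf}(X)^{\mathrm{gr}})[\omega^{-1}]\big).$$
The homotopy groups of $K_\Lambda(X)$ are $K_n(X)\otimes\Lambda$. The basis $1,q,\dots,q^{\varphi(k)-1}$ identifies $K_\Lambda$ with $K[1/k]^{\varphi(k)}$. In particular, $K[1/k]$ is a natural retract of $K_\Lambda$.

By (P3), the functors $\mathbf N$ and $\delta_*$ induce natural transformations on $\mathcal Q$:
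$$K\xrightarrow{\ \nu\ }H\xleftarrow{\ \delta_*\ }K_\Lambda .$$

**Proposition 5.1.** *The presheaf $H$ is a sheaf on $\mathcal Q$. It is unchanged if $\mathcal C(X/Y)$ is replaced by its subcategory of objects supported on $Z$.*

*Proof.* Write $\mathcal C=\mathcal C(X/Y)$. For $V\to W$ quasi-compact and étale, let $\mathcal C_V$ be the thick subcategory of graded $\mathcal A|_V$-modules generated by the $P\otimes F|_V$, with $P\in\operatorname{Perf}(V)$ and $F\in\mathcal C$. We claim that
$$\mathcal C_V\simeq\operatorname{Perf}(V)\otimes_{\operatorname{Perf}(W)}\mathcal C.\tag{5.1}$$
For $F,F'\in\mathcal C$, the sheaf $\mathcal Hom(F,F')$ of graded $\mathcal A$-linear maps is quasi-coherent, because $F$ is almost perfect and $F'$ is bounded. On both sides of (5.1), the maps from $P\otimes F$ to $P'\otimes F'$ are therefore the sections over $V$ of $P^\vee\otimes P'\otimes\mathcal Hom(F,F')$. These objects generate both sides, so (5.1) follows.

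Put $h(V)=\mathbb K(\mathcal C_V)[\omega^{-1}]$. By (5.1), this is the value at $\operatorname{Perf}(V)$ of a localizing invariant of $\operatorname{Perf}(W)$-linear categories. Such invariants have localization sequences and satisfy Nisnevich descent [CMNN, Appendix A].

We show that $h(V)=0$ when $V$ maps to $W\setminus Z$. A geometric point of $\operatorname{Spec}\mathcal A$ is represented in a chart by a cycle $\sum[(x_i,t_i)]$ on $U\times\mathbb A^1$, with $\prod t_i=1$. If the point does not lie over $Z$, the $x_i$ are not all equal. After extending scalars to the field of the point, choose a function $b$ on $U$ whose values at the $x_i$ are $0$ or $1$, with both values occurring. Let $r$ be the number of indices with $b(x_i)=1$, so that $0<r<k$. The $r$th elementary symmetric function of
$$b(x_1)t_1,\ \dots,\ b(x_k)t_k$$
has weight $r$, and its value at our point is $\prod_{b(x_i)=1}t_i\ne0$. Thus, away from $Z$, the sections of nonzero weight generate the unit ideal of $\pi_0\mathcal A$.

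If $V$ is affine, choose finitely many such generators, of nonzero weights $r_1,\dots,r_s$. Their Koszul complex is zero. By additivity, $\prod(1-q^{r_i})$ annihilates $K_*(\mathcal C_V)$. Hence $h(V)=0$. The vanishing for general $V$ follows by Nisnevich excision, using a scallop decomposition [SAG, §3.4.2].

The localization sequence now gives the assertion about supports. Also $h(W)\simeq h(V)$ for every open $V\supset Z$, by Mayer–Vietoris for $W=V\cup(W\setminus Z)$.

For $X'\subset X$ open, we have $\mathcal C_{X'^{(k)}}=\mathcal C(X'/Y)$. This is because every perfect complex on $X'$ is a retract of the restriction of one on $X$ [TT]. Finally, suppose $X=X_1\cup X_2$. Then
$$X_1^{(k)}\cap X_2^{(k)}=(X_1\cap X_2)^{(k)},\qquad X_1^{(k)}\cup X_2^{(k)}\supset Z.$$
So Mayer–Vietoris for $h$ gives Mayer–Vietoris for $H$. Since $H(\emptyset/Y)$ is contractible, $H$ is a sheaf. ∎

**Proposition 5.2.** *For $X/Y\in\mathcal Q_0$, the map $\delta_*:K_\Lambda(X)\to H(X/Y)$ is an equivalence.*

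*Proof.* Write $X=\operatorname{Spec}B$ and $R=N_A(B)$. Let $I$ be the kernel of $\pi_0R\to B$, and let $C\subset B$ be its image.

There is exactly one geometric point of $\operatorname{Spec}R$ over $k[x]$, because the values of $e_1,\dots,e_k$ determine the multiset of the $t_i$. So $V(I)$ is the preimage of $Z$, and $\operatorname{Spec}B\to\operatorname{Spec}C$ is a finite universal homeomorphism. The ring $C$ contains $kb$ for every $b\in B$, since $kb$ is the image of $\sum 1\otimes\dots\otimes b\otimes\dots\otimes1$. Hence $C[1/k]=B[1/k]$.

The residue field extensions of $C\subset B$ are thus purely inseparable, of degrees invertible in $\mathbb Z[1/k]$. For such an extension, transfer and base change compose in either order to multiplication by the degree. Localization and noetherian induction give
$$K_*(B)[1/k]=G_*(B)[1/k]\xrightarrow{\ \sim\ }G_*(C)[1/k].\tag{5.2}$$

Let $\mathcal D$ be the category of all coherent graded $R$-modules supported on $V(I)$. It is generated as a thick subcategory by the weight shifts of the modules $C/\mathfrak p$, with $\mathfrak p$ prime. We claim that these lie in $\mathcal C(X/Y)$.

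Let $\mathfrak q\subset B$ be the prime over $\mathfrak p$. The module $B/\mathfrak q$ is perfect over the regular ring $B$, so it lies in $\mathcal C(X/Y)$. For some $n\ge1$, there is an injection $(C/\mathfrak p)^n\to B/\mathfrak q$ whose cokernel has smaller support. The claim follows by noetherian induction.

So $\mathcal D$ is the subcategory of $\mathcal C(X/Y)$ supported on $Z$. By the theorem of the heart [Ba] and Quillen's dévissage,
$$K_n(\mathcal D)=G_n(C)\otimes\mathbb Z[q]/(q^k-1)\qquad(n\ge0).$$
Now invert $\omega$, and apply (5.2) and Proposition 5.1. ∎

## 6. The local Riemann–Roch formula

The following statement involves no properness.

**Theorem 6.1.** *The two natural transformations $K\to H$ on $\mathcal Q$ given by*
$$x\mapsto\nu(x)\qquad\text{and}\qquad x\mapsto\delta_*\big(\theta^k(-L_{X/Y})\,\psi^k(x)\big)$$
*are homotopic.*

*Proof.* On $\mathcal Q_0$, use Proposition 5.2 to define $\rho=\delta_*^{-1}\nu:K\to K_\Lambda$. By Proposition 5.1 and Theorem 3.1, it suffices to construct a natural homotopy
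$$\rho_{X/Y}(x)\simeq\theta^k(-L_{X/Y})\,\psi^k(x)\qquad\text{on }\mathcal Q_0.\tag{6.1}$$
By Theorem 3.1, $\rho$ extends to a transformation $K\to K_\Lambda$ on all of $\mathcal Q$.

For $S\in\mathrm{Sm}$ and $L\in\mathcal P(S)$, the projection $\pi:\mathbb V(L)=\operatorname{Spec}\operatorname{Sym}L\to S$ is an object of $\mathcal Q$. Let $s$ be its zero section. Define a transformation $\tau:\mathcal P\times K\to K_\Lambda$ on $\mathrm{Sm}$ by
$$\tau(L,x)=s^*\rho_{\mathbb V(L)/S}(\pi^*x).$$

**Step 1. There is a natural homotopy $\rho_{X/Y}(x)\simeq\tau(L_{X/Y},x)$ on $\mathcal Q_0$.**

We deform the diagonal to its normal bundle. For an augmented polynomial $B$-algebra $R$ with augmentation ideal $J$, put
$$\widetilde R=R[u,J/u]\subset R[u^{\pm1}].$$
This is an augmented polynomial $B[u]$-algebra. Extend the construction by sifted colimits to all $B$ and all augmented $B$-algebras $R$. It commutes with base change and colimits, and preserves finite presentation. There is a natural map $R\to\widetilde R$ compatible with the augmentations, and
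$$\widetilde R[1/u]=R[u^{\pm1}],\qquad\widetilde R/u=\operatorname{Sym}_B(L_{R/B}\otimes_RB).\tag{6.2}$$
The composite $R\to\widetilde R/u$ factors naturally through $B$. All these statements are checked on polynomial algebras.

If $R$ is quasi-smooth over $B$, then $\widetilde R$ is quasi-smooth over $B[u]$. Indeed, the Tor-amplitude of its perfect cotangent complex can be checked at points, using (6.2). Similarly, a map of augmented quasi-smooth algebras that defines an open immersion induces an open immersion of deformations: by (6.2), the induced map is étale and injective on geometric points.

Apply this to $\mathrm{pr}_1:X\times_YX\to X$ with its diagonal section $\Delta$. We obtain an object $D/(X\times\mathbb A^1)$ of $\mathcal Q$, a section $\sigma$, and a map
$$p:D\to X\times_YX\xrightarrow{\mathrm{pr}_2}X.$$
These data are functorial in $X/Y\in\mathcal Q_0$. Consider
$$\sigma^*\rho_{D/X\times\mathbb A^1}(p^*x)\in K_\Lambda(X\times\mathbb A^1).$$
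By naturality of $\rho$, its restriction to $u=0$ is $\tau(L_{X/Y},x)$. Its restriction to $u=1$ is
$$\Delta^*\rho_{X\times_YX/X}(\mathrm{pr}_2^*x)\simeq\Delta^*\mathrm{pr}_2^*\rho_{X/Y}(x)=\rho_{X/Y}(x).$$
Since $X$ is regular, $K_\Lambda(X)\to K_\Lambda(X\times\mathbb A^1)$ is a natural equivalence. This proves Step 1.

**Step 2. For objects of $\mathcal Q_0$, the map $\rho$ has the following properties on $K_0$.**

* (a) It is additive.
* (b) $\rho_{X/Y}(\ell x)=\ell^k\rho_{X/Y}(x)$ for every line bundle $\ell$ on $Y$.
* (c) $\rho_{Y/Y}(1)=1$.
* (d) $\rho_{X/Y}\,i_*=i_*\,\rho_{X'/Y}$ for every closed immersion $i:X'\to X$ over $Y$ with $X'\in\mathrm{Sm}$.

For (a), write $\Gamma^j$ for the $j$th divided power over $A$. We have
$$\Gamma^k(M[t]\oplus M'[t])=\bigoplus_{j=0}^k\Gamma^j(M[t])\otimes\Gamma^{k-j}(M'[t]).$$
This gives a decomposition $N_A(M\oplus M')=\bigoplus N_j$ of graded $N_A(B)$-modules, with $N_k=N_A(M)$ and $N_0=N_A(M')$. The endomorphisms $\Gamma^k(t\oplus1)$ and $\Gamma^k(1\oplus t)$ act on $N_j$ with weights $j$ and $k-j$. Their product is $e_k=1$. Thus $(1-q^j)[N_j]=0$, and $[N_j]$ vanishes in $\pi_0H$ for $0<j<k$. So $\nu$ is additive on classes of projective modules. By (P3) it is additive on $K_0$.

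Properties (b) and (c) follow from $N_A(\ell\otimes M)=\ell^{\otimes k}\otimes N_A(M)$ and $N_A(A)=A$.

For (d), write $X'=\operatorname{Spec}B'$. Restriction of scalars along $N_A(B)\to N_A(B')$ sends $\mathbf N(E)$ to $\mathbf N(i_*E)$ and $\delta_*E$ to $\delta_*i_*E$. In particular it maps $\mathcal C(X'/Y)$ to $\mathcal C(X/Y)$. Apply it to the equation $\nu=\delta_*\rho_{X'/Y}$.

**Step 3. We compute $\tau$.**

Let $V,V'$ be vector bundles on $S\in\mathrm{Sm}$. Put $X=\mathbb V(V)$ and $Y=\mathbb V(V')$. Map $X$ to $Y$ by the projection to $S$ followed by the zero section. Then $X/Y\in\mathcal Q_0$, and its base change along $S\to Y$ is $\mathbb V(V\oplus V'[1])/S$. Identifying $K_0(X)$ and $K_0(Y)$ with $K_0(S)$, we get
$$\tau(V\oplus V'[1],x)=\rho_{X/Y}(x).$$
By (a), (b) and the splitting principle, this equals $c(V,V')\,\psi^k(x)$, where $c(V,V')=\rho_{X/Y}(1)$. By (c), $c(0,0)=1$.

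Apply (d) to the class $1$ and the zero sections $S\to X$ and $S\to Y$. By the Koszul resolution,
$$c(V,V')\,\psi^k(\lambda_{-1}V)=\lambda_{-1}(V)\,c(0,V'),\qquad\psi^k(\lambda_{-1}V')=\lambda_{-1}(V')\,c(0,V').$$
Since $\psi^k(\lambda_{-1}V)=\theta^k(V)\lambda_{-1}(V)$, it follows that
$$\lambda_{-1}(V)\,\lambda_{-1}(V')\,\big(c(V,V')\theta^k(V)-\theta^k(V')\big)=0.$$

All these classes are natural in $(S,V,V')$. For fixed ranks, the natural classes with values in $K_0\otimes\Lambda$ form a power series ring over $\Lambda$, by the computation for Grassmannians. This ring is a domain, and $\lambda_{-1}(V)$ and $\lambda_{-1}(V')$ are nonzero in it. Hence $c(V,V')=\theta^k(V'-V)$.

By Lemma 2.2, $\tau$ is homotopic to $(L,x)\mapsto\theta^k(-L)\psi^k(x)$. Together with Step 1, this proves (6.1). ∎

## 7. Proofs of the main theorems

### Proof of Theorem A

First let $f$ be a proper object of $\mathcal Q$. Then $g:W\to Y$ is proper, so $g_*$ preserves coherence. By the projection formula it also preserves finite Tor-amplitude over $Y$. It therefore maps $\mathcal C(X/Y)$ to $\operatorname{Perf}(Y)^{\mathrm{gr}}$, and induces
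$$g_*:H(X/Y)\to K_\Lambda(Y),\qquad g_*\delta_*=f_*.$$

Theorem 6.1 for $Y/Y$ identifies $\psi^k$ with the map $K(Y)\to K_\Lambda(Y)$ induced by $N_A$. Using Proposition 4.3, (P3) and Theorem 6.1 for $X/Y$, we obtain
$$\psi^kf_*x\ \simeq\ N_A(f_*x)\ \simeq\ g_*\nu(x)\ \simeq\ g_*\delta_*\big(\theta^k(-L_f)\psi^kx\big)\ \simeq\ f_*\big(\theta^k(-L_f)\psi^kx\big).$$
All these homotopies are natural under base change. Composing with the retraction $K_\Lambda\to K[1/k]$ proves the theorem over affine bases of finite type.

The space of proper quasi-smooth derived $A$-schemes commutes with filtered colimits of ordinary rings $A$ [To, §§1–2]. Their $K$-theory commutes with these colimits too. So the natural homotopy extends to all affine bases. By Zariski descent on $Y$, it extends to all bases.

As noted in §2, we may take the homotopy to be pointed. Passing to the fibres of the pullback maps along $Y'\to Y$ gives the relative statement. ∎

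### Proof of Theorem B

We first recall the weight decomposition in the generality needed.

On $\mathrm{Sm}$ there is a decomposition of presheaves of spectra $\mathbb K_{\mathbb Q}=\bigoplus_i\mathbb K^{(i)}$, with $\psi^k$ acting by $k^i$ on the $i$th summand [Ri, §5.3]. The summands with $i<0$ vanish, and $\mathbb K^{(0)}$ is the constant sheaf $\mathbb Q$ [So].

Left Kan extension and Zariski sheafification preserve direct sums. Sections commute with direct sums, since our schemes are quasi-compact and quasi-separated. We obtain a natural decomposition of the sheafification of $\tau_{\ge0}\mathbb K_{\mathbb Q}$ on derived schemes. This sheaf computes the absolute and relative rational $K$-groups in degrees $n\ge0$. By Lemma 2.1, $\psi^k$ still acts by $k^i$ on the $i$th summand. Thus
$$K_n(X,X')_{\mathbb Q}=\bigoplus_{i\ge0}K_n(X,X')^{(i)},\qquad K_0(X)^{(0)}=H^0(X,\mathbb Q).$$

Let $x=\sum_{i\ge1}x_i\in K_0(X)_{\mathbb Q}$ have rank zero, with $x_i\in K_0(X)^{(i)}$. Newton's formula gives
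$$\sum_n\gamma^n(x)s^n=\exp\Big(\sum_ix_i\,p_i(s)\Big),\qquad p_1=s,\quad p_{i+1}=s(1-s)p_i'.$$
The polynomial $p_i$ has degree $i$ and leading coefficient $(-1)^{i-1}(i-1)!$. Hence $\gamma^n(x)\in\bigoplus_{i\ge n}K_0(X)^{(i)}$. Conversely, $\gamma^i(mx_i)$ is a polynomial in $m\in\mathbb Z$ with values in $F^i$, and its linear coefficient is a nonzero multiple of $x_i$. So $x_i\in F^i$. Therefore
$$F^nK_0(X)_{\mathbb Q}=\bigoplus_{i\ge n}K_0(X)^{(i)},\qquad\operatorname{Gr}^nX=K_0(X)^{(n)}.$$
The same formula shows that the total Chern class of $x$ is $\exp\sum(-1)^{i-1}(i-1)!\,x_i$. This says that $\operatorname{ch}$ is the identity under these identifications.

By Lemma 2.1, there is a multiplicative operation $\operatorname{Td}:K\to K_{\mathbb Q}$ with $\operatorname{Td}(\ell)=\log(\ell)/(\ell-1)$ for line bundles. It satisfies
$$\operatorname{Td}(L)=\operatorname{td}(L^\vee),\qquad\psi^k\operatorname{Td}(L)=k^{\operatorname{rk}L}\,\theta^k(-L)\operatorname{Td}(L).$$
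Indeed, both identities hold on $\mathrm{Sm}$ by the splitting principle. They extend by Lemma 2.1, applied to the first identity one component at a time.

Put $f_!(y)=f_*(\operatorname{Td}(L_f)^{-1}y)$. For $y\in K_n(X,X')^{(i)}$, Theorem A gives
$$\psi^kf_!(y)=f_*\big(\theta^k(-L_f)\,(\psi^k\operatorname{Td}(L_f))^{-1}\,k^iy\big)=k^{i-d}f_!(y).$$
This proves (3).

Finally, $f_*x=f_!(\operatorname{Td}(L_f)\,x)$ and $\operatorname{Td}(L_f)\in1+F^1$. So $f_*F^i\subset F^{i-d}$, and the map induced by $f_*$ on $\operatorname{Gr}$ is $f_!$. This proves (1). The identity $f_*x=f_!(\operatorname{Td}(L_f)\,x)$ is then (2). ∎
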